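\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\jj}{\mathbf j}
\newcommand{\dn}{\partial_{\mathbf n}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Infinitely Many Minimal Disks]
{Smooth Jordan Curves Bounding Infinitely Many Minimal Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze the classical Plateau problem near a boundary branch point. We construct a smooth
Jordan curve in $\R^3$ which bounds infinitely many strictly stable immersed minimal disks,
and another one which bounds a continuous family of minimal disks.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

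This paper concerns the number of solutions of the classical Plateau problem
\begin{equation}\label{eq-Plateau}
\Delta X=0,\quad |X_x|=|X_y|,\quad X_x\cdot X_y=0\quad\text{in }U,
\end{equation}
where $U\subset\C$ is a smooth bounded simply connected domain and $X\in C(\overline U;\R^3)$
maps $\partial U$ homeomorphically onto a given Jordan curve $\Gamma$. Solutions are called
{\it minimal disks} bounded by $\Gamma$, and are counted up to reparametrization.
By a smooth Jordan curve we mean a $C^\infty$ embedding of the circle. For such a curve,
minimal disks are smooth in $\overline U$ by \cite{Hildebrandt}. The zeros of $\nabla X$ in
$\overline U$ are the {\it branch points}. A minimal disk without branch points, with unit normal
$\nu$, is {\it strictly stable} if the first Dirichlet eigenvalue of $-\Delta-|\nabla\nu|^2$ is positive.

Douglas \cite{Douglas} and Rad\'o \cite{Rado} proved that solutions exist. L\'evy and Courant
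\cite{Courant} proposed a curve, smooth except at one point, which bounds uncountably many of them;
see White \cite{WhiteBridge} for a rigorous treatment. The singular point is essential in that construction.

For regular curves, several results point toward finiteness. Nitsche \cite{Nitsche73} proved
uniqueness for analytic curves of total curvature at most $4\pi$. Tomi \cite{Tomi} proved that
an analytic curve bounds finitely many disks of least area. B\"ohme and Tromba \cite{BT} proved that
a generic smooth curve bounds finitely many minimal disks.

In the other direction, B\"ohme \cite{Boehme} found curves of total curvature slightly above $4\pi$
which bound more than any given finite number of minimal disks. Morgan \cite{Morgan76}, \cite{Morgan81}
and Gulliver and Hildebrandt \cite{GH} used rotational symmetry to produce continuous families of minimal
surfaces with a common boundary. Their boundaries either lie in $\R^4$ or have several components.

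These results leave two well-known questions; refer to \cite{NitscheBook} and \cite{Yau}.
Does every smooth Jordan curve in $\R^3$ bound only finitely many minimal disks, or at least only
finitely many stable ones? Can such a curve bound a continuous family of minimal disks?
To our knowledge, both have remained open. We answer them as follows.

\begin{theorem}\label{thm-stable}
For any $\varepsilon>0$, there exists a smooth Jordan curve in $\R^3$, of total curvature less than
$4\pi+\varepsilon$, which bounds infinitely many strictly stable minimal disks without interior or boundary branch points.
\end{theorem}

\begin{theorem}\label{thm-family}
For any $\varepsilon>0$, there exists a smooth Jordan curve in $\R^3$, of total curvature less than
$6\pi+\varepsilon$, which bounds a family $\{X_c\}_{|c|<c_0}$ of distinct minimal disks depending smoothly on $c$.
Each $X_c$ has exactly one branch point, which lies on the boundary, and the normal velocity
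$\partial_cX_c\cdot\nu$ vanishes nowhere in $U$.
\end{theorem}

The constant $4\pi$ is the threshold in Nitsche's uniqueness theorem.
We do not claim that our disks are embedded or have least area,
and we say nothing about analytic curves.

Our method comes from the work of Han and Li \cite{HanLi} on singular solutions of the Yamabe equation.
They correct solutions of the linearized equation to approximate solutions of arbitrarily high order.
They then invert the linearized operator, with finitely many modes treated separately, and obtain
an actual solution which agrees with the approximate one to the same order.
We apply this scheme to a boundary branch point which slides along the curve. Its displacement $c$ takes the
place of the distance to the singularity, and the exceptional modes produce a finite dimensional obstruction $s(c)$.

For Theorem \ref{thm-stable}, approximate solutions let us prescribe the leading Taylor coefficients of $s$
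at an arbitrarily high order. We can therefore create new zeros of $s$ by perturbations of the curve which are small
in $C^\infty$. For Theorem \ref{thm-family}, we make $s$ vanish to a high order at $c=0$ and then correct the curve
so that $s$ vanishes on an interval. This is possible because, along a family of branched disks, the linearization of $s$
with respect to the curve is essentially an elliptic system of fractional order in $c$.

We use several other known ideas. The limit disks in Theorem \ref{thm-stable} have boundary branch points
of the kind discovered by Gulliver \cite{Gulliver}. The approximate solutions in Section \ref{sec-approx} are generated by
meromorphic reparametrizations, as are the forced Jacobi fields of \cite{BT} and the higher variations of
\cite{Tromba}. The branch point is resolved by half of Enneper's surface, studied by White \cite{WhiteEnneper}.
We write the boundary condition as a Riemann--Hilbert problem, an approach going back to Garnier \cite{Garnier},
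and the final iteration is that of Nash and Moser \cite{Moser}.

In Section \ref{sec-linear}, we invert the linearized equation and pass from approximate solutions to actual ones.
We prove Theorem \ref{thm-stable} in Section \ref{sec-approx} and Theorem \ref{thm-family} in Section \ref{sec-family}.

\section{Linearized Equations}\label{sec-linear}

In this section, we write the Plateau problem in a form which stays elliptic at boundary branch points,
and we solve it near two plane curves up to a finite dimensional obstruction.

Identify $\R^3$ with $\C\times\R$, and let $e_1,e_2,e_3$ be the standard basis.
A pair $\psi=(p,q)$ of holomorphic functions gives a solution of \eqref{eq-Plateau} by the Weierstrass formula
\[
X=\Re\int\Phi(\psi)\,dz,\qquad \Phi(p,q)=\big(p^2-q^2,\,-i(p^2+q^2),\,2pq\big).
\]
The induced metric is $|\psi|^4|dz|^2$, the Gauss curvature is $-4|pq'-qp'|^2|\psi|^{-8}$, and the unit normal is
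\begin{equation}\label{eq-normal}
\nu=|\psi|^{-2}\big(-2p\bar q,\ |p|^2-|q|^2\big).
\end{equation}
A {\it Jacobi field} is a solution of $\Delta J+|\nabla\nu|^2J=0$. If $\dot\psi$ is holomorphic, then
\begin{equation}\label{eq-Y}
Y=\Re\int\Phi'(\psi)\dot\psi\,dz
\end{equation}
is the velocity of a family of minimal surfaces, and hence $Y\cdot\nu$ is a Jacobi field.

On $\C^2$, set
\[
H(P,Q)=\Re\Phi(P,Q)=\big(P^2-\bar Q^2,\,2\Re(PQ)\big),\qquad \jj(P,Q)=(-i\bar Q,\,i\bar P).
\]
In the coordinates $Z_1=P+\bar Q$ and $Z_2=\bar P-Q$, the map $\jj$ is multiplication by $-i$, and
$H=(Z_1\bar Z_2,\frac12(|Z_1|^2-|Z_2|^2))$ is the Hopf map. Hence, for $S\ne0$ and $\kappa\ge0$,
\begin{equation}\label{eq-Hopf}
H(\Psi)=\kappa H(S)\iff \Psi=(a+b\jj)S\ \text{ with }a,b\in\R,\ a^2+b^2=\kappa.
\end{equation}

Fix a smooth bounded convex domain $U$ in the upper half-plane, symmetric about the imaginary axis, with
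$[-1,1]\subset\partial U$. Let $z(\sigma)$ be the arclength parametrization of $\partial U$ with $z(\sigma)=\sigma$ for
$|\sigma|\le1$. We require $d|z|/d\sigma>0$ where $\Re z>0$. A large disk centered at $i$, cut along
the real axis and with its corners rounded, has these properties. Let $\varrho(\sigma)$ be the continuous
square root of $z'(\sigma)$ with $\varrho(0)=1$. It is antiperiodic, and $\partial_\sigma X=H(\varrho\psi)$.

We treat two cases, indexed by the number $n$ of zeros $x_j$ of a polynomial $p_0$:
\[
n=1:\ \ p_0=z,\ x_1=0;\qquad\quad n=2:\ \ p_0=z(z-\eta),\ x_1=0,\ x_2=\eta.
\]
Here, $\eta>0$ is small and fixed. Set $F_0=\int_0^zp_0^2\,dz$, $u_0=\int_0^\sigma|p_0|^2d\sigma$,
$L=\oint|p_0|^2d\sigma$, and $t_j=u_0(x_j)$. Define $\gamma_0:\R/L\mathbb Z\to\C$ by
$\gamma_0(u_0(\sigma))=F_0(z(\sigma))$.

Since $\gamma_0(t)=t$ on $u_0([-1,1])$, the curve $\gamma_0$ is smooth and has unit speed.
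Its tangent angle $2\arg p_0+\arg z'$, made continuous, is nondecreasing. Its total curvature is $2\pi(n+1)$.
Let $\omega(t)$ be the continuous square root of $\gamma_0'(t)$ with $\omega(0)=1$. Then, $\varrho p_0=a_0\,\omega(u_0)$
for a smooth real function $a_0$, which is antiperiodic if $n=1$ and periodic if $n=2$.

For $k=3$ or $5$, two distinct points $z,\tilde z\in\partial U$ satisfy $z^k=\tilde z^k$ exactly when
$\tilde z=-\bar z$ and $\Re z^k=0$. These crossings are transversal, because $|z|$ and $\arg z$ have nonzero
derivatives there. Thus, $\gamma_0$ has one double point if $n=1$. By perturbation from $\eta=0$, it has
two double points if $n=2$.

For a function on $\partial U$ with harmonic extension $h$, consider the functionals
\begin{equation}\label{eq-ell}
\ell_1=h_y(x_1),\quad \ell_2=h_{xy}(x_1),\quad \ell_3=h_y(x_2),\quad \ell_4=h_{xy}(x_2).
\end{equation}
Their kernels are derivatives of the Poisson kernel. Those of $\ell_1,\ell_2$ have poles of orders $2,3$ at $x_1$,
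those of $\ell_3,\ell_4$ have poles of orders $2,3$ at $x_2$, and there are no other singularities.

We choose smooth maps $\xi_k:\R/L\mathbb Z\to\R e_3$, $1\le k\le 2n-1$, which vanish near the points $t_j$.
If $n=1$, we take $\xi_1\cdot e_3$ nonnegative and not identically zero. If $n=2$, we take them so that the matrix
\begin{equation}\label{eq-dual}
\big(\ell_j(\xi_k(u_0)\cdot e_3)\big)_{1\le j,k\le 2n-1}\quad\text{is invertible}.
\end{equation}
By the Hopf lemma, \eqref{eq-dual} also holds for $n=1$. We write $s\xi=\sum s_k\xi_k$.

Let $\gamma:\R/L\mathbb Z\to\R^3$ be close to $\gamma_0$, and let $s\in\R^{2n-1}$ and $v\in\R^3$ be small. Set
\[
T=(W,T_3)=\gamma'+s\xi'+v.
\]
Let $\varpi$ be the square root of $W/|W|$ close to $\omega$, and write $\sqrt{|W|+iT_3}=A+iB$ with $A>0$.
Then, $S=(\varpi A,\bar\varpi B)$ satisfies $H(S)=T$. We study the system
\begin{equation}\label{eq-system}
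\varrho\psi=(a+b\jj)S(u),\qquad u'=a^2+b^2\quad\text{on }\partial U,
\end{equation}
for the unknown $w=(\psi,a,b,u,s,v)$, together with the conditions
\begin{equation}\label{eq-side}
\begin{split}
&u(x_j)=t_j+c\ \text{ and }\ a(x_j)=0\quad\text{for }j\le n,\\
&u(\sigma_j)=u_0(\sigma_j)\quad\text{for }j\le 3-n,\qquad\quad b(0)=0\quad\text{if }n=2.
\end{split}
\end{equation}
Here, $c$ is a small parameter, and $\sigma_1=1$, $\sigma_2=-1$.

Fix an integer $r\ge1$. We take $\psi$ holomorphic and in $C^{r,1/2}(\overline U)$, $a,b$ real and in $C^{r,1/2}$ with the
periodicity of $a_0$, and $u-u_0$ periodic and in $C^{r+1,1/2}$. We write \eqref{eq-system}--\eqref{eq-side} as
$\mathcal N(w;c,\gamma)=0$, where the errors in \eqref{eq-system} are measured in $C^{r,1/2}$.
The map $\mathcal N$ is of class $C^k$ when $\gamma$ ranges in $C^{r+2+k}$. For $c=0$ and $\gamma=\gamma_0$, we have the solution
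$w_0=((p_0,0),a_0,0,u_0,0,0)$.

By \eqref{eq-Hopf}, any solution satisfies $\partial_\sigma X=u'T(u)$. An integration over $\partial U$ gives $v=0$.
We normalize $X$ by $X(0)=\gamma(c)$, and obtain
\begin{equation}\label{eq-boundary}
X=\gamma(u)+s\xi(u)\quad\text{on }\partial U.
\end{equation}
If $s=0$, $\gamma$ is a Jordan curve, and $\psi$ has finitely many zeros, then $u$ is strictly increasing and
$X$ is a minimal disk bounded by $\gamma$.

Similarly, suppose $\dot w$ solves the linearization of \eqref{eq-system} at a solution, for a variation $f$ of $\gamma$.
Then, $\dot v=0$ and, with a suitable constant of integration in \eqref{eq-Y},
\begin{equation}\label{eq-boundary-Y}
Y=T(u)\dot u+f(u)+\dot s\xi(u)\quad\text{on }\partial U.
\end{equation}
The first term on the right is orthogonal to $\nu$.

\begin{lemma}\label{lemma-iso}
The operator $\mathcal L=D_w\mathcal N(w_0;0,\gamma_0)$ is an isomorphism.
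\end{lemma}

\begin{proof}
We recall the index of the Riemann--Hilbert problem. Let $\vartheta$ be a smooth unimodular function whose argument
increases by $k\pi$ along $\partial U$. Then, $f\mapsto\Im(f/\vartheta)$ is a Fredholm operator of real index $k+1$ from holomorphic functions
to real functions with the periodicity of $\vartheta$. Indeed, a conformal map and division by a nonvanishing holomorphic function reduce
this to $\vartheta=z^{k/2}$ on the unit circle, where Fourier series apply.

Modulo compact terms and the finite dimensional parts, $\mathcal L$ is triangular, with diagonal entries
\[
(\dot p,\dot a)\mapsto\varrho\dot p-\omega(u_0)\dot a,\qquad
(\dot q,\dot b)\mapsto\varrho\dot q-i\bar\omega(u_0)\dot b,\qquad \dot u\mapsto\dot u'.
\]
Their indices are $n+1$, $-n-1$, and $0$. There are $2n+2$ unknowns $(s,v)$ and $2n+2$ conditions in \eqref{eq-side}.
Hence, $\mathcal L$ has index zero.

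Suppose $\mathcal L\dot w=0$. The function $h=Y\cdot e_3$ is harmonic, with $h_x-ih_y=2p_0\dot q$ and with boundary values
$\dot s\xi(u_0)\cdot e_3$. We have $\dot\psi(x_j)=(0,i\dot b(x_j))$. Thus, $\ell_1,\dots,\ell_{2n-1}$ vanish on $h$.
By \eqref{eq-dual}, we get $\dot s=0$, $h=0$, and $\dot q=0$.

Now $Y$ is tangent to the surface, so that $Y=dX(V)$ for a vector field $V$. The variation of the induced metric is conformal,
and hence $V$ is holomorphic. Since $Y(x_j)=0$ and $\dot\psi(x_j)=0$, we have $Y=O(|z-x_j|^3)$ and $V=O(|z-x_j|)$.
By \eqref{eq-boundary-Y} and \eqref{eq-side}, $V$ is tangent to $\partial U$ and vanishes at three boundary points.
Transplanted to the unit disk, such a field is a quadratic polynomial by reflection. Therefore, $V=0$ and $Y=0$.
It follows that $\dot\psi$, $\dot u$, $\dot a$, and $\dot b$ vanish.
\end{proof}

\begin{prop}\label{prop-solve}
There is an arbitrarily small ball $\mathfrak B$ centered at $w_0$ with the following property.
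For $c$ near $0$ and $\gamma$ near $\gamma_0$ in $C^{r+3}$, the equation $\mathcal N(w;c,\gamma)=0$ has a unique solution
$w(c,\gamma)\in\mathfrak B$. It is of class $C^k$ in $(c,\gamma)\in\R\times C^{r+2+k}$ for each $k\ge1$. Moreover,
for any $\widehat w\in\mathfrak B$,
\begin{equation}\label{eq-approx}
\|w(c,\gamma)-\widehat w\|\le C\|\mathcal N(\widehat w;c,\gamma)\|.
\end{equation}
\end{prop}

\begin{proof}
The map $w\mapsto w-\mathcal L^{-1}\mathcal N(w;c,\gamma)$ sends a small ball to itself and has Lipschitz constant at most $1/2$.
This gives the solution and \eqref{eq-approx}. The implicit function theorem gives the regularity.
\end{proof}

For $\gamma=\gamma_0$, the system is invariant under a simultaneous change of sign of $q,b,s,v_3$. By uniqueness,
\begin{equation}\label{eq-planar}
w(c,\gamma_0)=((p_c,0),a_c,0,u_c,0,0).
\end{equation}
This is a family of plane disks with sliding branch points. The function $F_c=c+\int_0^zp_c^2dz$ equals $\gamma_0(u_c)$ on $\partial U$.
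Also, $p_c(x_j)=0$, and $p_c$ is real on $[-1/2,1/2]$, so it extends holomorphically across this segment.

To end this section, we describe what happens when a branch point opens up.

\begin{lemma}\label{lemma-positive}
Fix $x_0\in(-1,1)$. Consider a sequence of triples $(\phi,\beta,Y)$, where $\phi$ is a holomorphic pair,
bounded in $C^{1,1/2}(\overline U)$ with $|\phi'-(1,0)|\le1/10$, $\beta\ne0$ is real, and $Y$ is bounded in $C^2(\overline U;\R^3)$.
Suppose
\[
\beta\to0,\quad \phi(x_0)/\beta\to(0,i),\quad \phi'(x_0)\to(1,0),\quad Y(x_0)\to e_1.
\]
Then, far enough along the sequence, $\phi$ has no zeros in $\overline U$ and the following holds. Let $\nu$ be given by \eqref{eq-normal} for $\phi$.
If $J=-\beta\,Y\cdot\nu$ is a Jacobi field which is nonnegative on $\partial U$ and vanishes on a fixed boundary interval around $x_0$,
then $J>0$ in $U$.
\end{lemma}

\begin{proof}
We have $|\phi(z)-(z-x_0,i\beta)|\le|z-x_0|/10+o(\beta)$. Hence, $\phi$ has no zeros, and $\nu\cdot e_3>0$ for $|z-x_0|\ge2|\beta|$.

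Write $z=x_0+|\beta|\zeta$. On the closed half-disk $|\zeta|\le2$, we have $\phi/|\beta|\to(\zeta,i\operatorname{sgn}\beta)$ in $C^1$.
By \eqref{eq-normal}, $J/|\beta|\to2\Im\zeta/(1+|\zeta|^2)$ in $C^1$. Since $J=0$ for real $\zeta$, we get $J>0$ on the part of this half-disk where $\Im\zeta>0$.

On the rest of $U$, the function $\nu\cdot e_3$ is a positive Jacobi field. The maximum principle applied to $J/(\nu\cdot e_3)$ finishes the proof.
\end{proof}

\section{Approximate Solutions and Stable Disks}\label{sec-approx}

In this section, we prove Theorem \ref{thm-stable}. We take $n=1$ and $r=1$, and we write $\beta=b(0)$. Then,
\begin{equation}\label{eq-psi0}
\psi(0)=\beta\,\jj S(c).
\end{equation}

Let $\mathcal F$ be the Fr\'echet space of holomorphic functions in $C^\infty(\overline U)$ which vanish to infinite order at $0$.
For any holomorphic $q\in C^\infty(\overline U)$ with $q=O(z^{13})$, let $X_q$ be the surface with $\psi=(z,q)$ and $X_q(0)=0$.
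Define its boundary curve $\gamma_q$ by
\[
\gamma_q(u_0(\sigma))=X_q(z(\sigma)).
\]
Near $0$, we have $t=\sigma^3/3$ and $d/dt=\sigma^{-2}d/d\sigma$. It follows that $\gamma_q$ is smooth if $q\in\mathcal F$,
and that $q\mapsto\gamma_q$ is continuous from the $C^{12}$-norm to the $C^4$-norm.

We always assume that $\|q\|_{C^{12}}$ is less than a small fixed constant. Then, $|q/z|\le1/2$ and Proposition \ref{prop-solve}
applies to $\gamma_q$. By \eqref{eq-Hopf} and uniqueness, $w(0,\gamma_q)$ has $\psi=(z,q)$, $u=u_0$, and $s=0$.

We will use the following approximation. If $R=O(z^{M+1})$ is a polynomial and $\tau>0$, then
\begin{equation}\label{eq-flat}
R\exp\big(-\tau(-iz)^{-1/2}\big)\in\mathcal F,\quad\text{and it tends to $R$ in $C^M(\overline U)$ as }\tau\to0.
\end{equation}
Indeed, $\Re(-iz)^{-1/2}\ge|2z|^{-1/2}$, and the $j$-th derivative of the difference is $O(\tau|z|^{M+1/2-j})$.

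\begin{lemma}\label{lemma-expansion}
Let $m\ge5$ and $q=q_*+iR$, where $q_*\in\mathcal F$ and
\[
R=\lambda z^{3m-1}+\mu z^{3m}+O(z^{3m+1})
\]
is a polynomial with real coefficients. Then, $\gamma_q\in C^{2m-1}$, and $w(c,\gamma_q)$ satisfies
\[
s=s_mc^m+O(c^{m+1}),\qquad \beta=\beta_mc^m+O(c^{m+1}).
\]
Moreover, $|\lambda|\le C|s_m|$, with $C$ independent of $q$. If $\lambda=0$, then $s_m=0$ and $\beta_m$ is a positive multiple of $\mu$.
\end{lemma}

\begin{proof}
For real $x$, we have $X_q(x)=\big(x^3/3+\int_0^xR^2\big)e_1$, up to a smooth term vanishing to infinite order.
Since $\int_0^xR^2$ is a polynomial which is $O(x^{6m-1})$, we get $\gamma_q\in C^{2m-1}\subset C^{m+4}$.
Hence, $\mathcal N(\cdot\,;\cdot\,,\gamma_q)$ and $w(\cdot,\gamma_q)$ are of class $C^{m+1}$.

{\it Step 1.} We construct approximate solutions. Set $g=q/z$ and $D=z^{-2}\partial_z$. With the notation of \eqref{eq-planar}, define
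\[
\widehat\psi_k=p_c\,\Big(1,\ \sum_{j=0}^k\frac{(F_c-F_0)^j}{j!}D^jg\Big).
\]
Note that $Dz^l=lz^{l-3}$ and $D\mathcal F\subset\mathcal F$. Thus, $D^jg$ is smooth and vanishes at $0$ for $j<m$, while
\begin{equation}\label{eq-pole}
\frac{D^mg}{m!}=\frac{i\kappa\lambda}{z^2}+\frac{i\kappa'\mu}{z}+\text{a smooth function},
\end{equation}
with positive constants $\kappa,\kappa'$. Let $k=m-1$; if $\lambda=0$, we also allow $k=m$.
Since $p_c(0)=0$, the pair $\widehat\psi_k$ is then a smooth function of $c$ with values in $C^{1,1/2}(\overline U)$.

Define $G$ by $G(u_0(\sigma))=g(z(\sigma))$. Then, $\gamma_q'=H(\omega,\omega G)$. On $\partial U\setminus\{0\}$, the operator $D$ is differentiation
with respect to $F_0=\gamma_0(u_0)$. Taylor's formula along $\gamma_0$ gives, for each fixed $\sigma\ne0$ and any $k$,
\begin{equation}\label{eq-Taylor}
\varrho\widehat\psi_k=\Psi_c+O(c^{k+1}),\qquad \Psi_c=a_c\,\omega(u_c)\big(1,G(u_c)\big),\qquad H(\Psi_c)=u_c'\,\gamma_q'(u_c).
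\end{equation}
Set $\widehat w=(\widehat\psi_k,\widehat a,\widehat b,u_c,0,0)$, where $(\widehat a+\widehat b\jj)S(u_c)$ is the orthogonal projection of
$\varrho\widehat\psi_k$ onto the real span of $S(u_c)$ and $\jj S(u_c)$.

The error $\mathcal N(\widehat w;c,\gamma_q)$ is of class $C^{m+1}$ in $c$. By \eqref{eq-Taylor} and \eqref{eq-Hopf},
the Taylor coefficients of order at most $k$ of the error in \eqref{eq-system} vanish at each $\sigma\neq0$.
Being continuous in $\sigma$, they vanish identically.

At $\sigma=0$, we have $S(c)=(1,0)+O(c)$ and $\widehat\psi_{m-1}(0)=0$. If $\lambda=0$, we also have
$\widehat\psi_m(0)=(0,i\kappa'\mu c^m)+O(c^{m+1})$. In either case, $\widehat a(0)=O(c^{k+1})$.
Hence, $\mathcal N(\widehat w;c,\gamma_q)=O(c^{k+1})$, and \eqref{eq-approx} yields
\begin{equation}\label{eq-close}
w(c,\gamma_q)=\widehat w+O(c^{k+1}).
\end{equation}
This proves all assertions except the bound for $\lambda$, with $\beta_m=\kappa'\mu$ if $\lambda=0$.

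{\it Step 2.} We show that the double pole in \eqref{eq-pole} is an obstruction. By \eqref{eq-close} for $k=m-1$, the limits
\[
\dot\psi=\lim_{c\to0}c^{-m}(\psi-\widehat\psi_m),\qquad \dot u=\lim_{c\to0}c^{-m}(u-u_c)
\]
exist, and $\dot\psi+(0,i\kappa\lambda/z)\in C^{1,1/2}(\overline U)$. Therefore, $\Phi'(z,q)\dot\psi$ is in $C^{1,1/2}(\overline U)$ and
equals $-2i\kappa\lambda e_3$ at $0$.

Define $Y$ by \eqref{eq-Y} at the pair $(z,q)$. Subtract $H(\varrho\widehat\psi_m)$, given by \eqref{eq-Taylor},
from the $\sigma$-derivative of \eqref{eq-boundary}, and divide by $c^m$. With a suitable constant of integration, we find
\[
Y=\gamma_q'(u_0)\dot u+s_m\xi_1(u_0)\quad\text{on }\partial U.
\]
Thus, $J=Y\cdot\nu$ is a Jacobi field of $X_q$ with boundary values $s_m\xi_1(u_0)\cdot\nu$.
Since $\nu(0)=e_3$ and $\nabla\nu(0)=0$, we have $J_y(0)=2\kappa\lambda$. On the other hand, $\nu\cdot e_3\ge3/5$.
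The maximum principle for $J/(\nu\cdot e_3)$ and the Schauder estimate give $|J_y(0)|\le C|s_m|$.
\end{proof}

We call $c$ {\it good} for $\gamma$ if $w(c,\gamma)$ has the following properties: $s=0$, $\partial_cs\ne0$,
$\psi$ has no zeros in $\overline U$, and $X$ is strictly stable. By the implicit function theorem and the continuity of the
first eigenvalue, any curve $C^4$-close to $\gamma$ then has a good value close to $c$.

\begin{prop}\label{prop-dense}
Let $\delta>0$. The functions $q\in\mathcal F$ for which $\gamma_q$ has a good value in $(-\delta,\delta)$ form an open dense subset
of our neighborhood of $0$ in $\mathcal F$.
\end{prop}

\begin{proof}
We have just observed the openness. Fix $q_*\in\mathcal F$ in this neighborhood, an integer $M\ge12$, and $m\ge5$ with $3m-1>M$. Consider
\[
q=q_*+i\big(\lambda z^{3m-1}+\lambda'z^{3m+2}+\mu z^{3m+3}\big),
\]
with small real $\lambda,\lambda',\mu$. The curve $\gamma_q\in C^{2m-1}$ depends polynomially on these parameters.
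By Lemma \ref{lemma-expansion}, we can write $s=c^m\tilde s$ and $\beta=c^m\tilde\beta$, where $\tilde s,\tilde\beta$ are $C^1$ in all variables.
The same lemma gives $\partial_\lambda\tilde s\ne0$ at $(c,\lambda)=(0,0)$.

For $\lambda=0$, the lemma also applies with $m+1$ in place of $m$. Hence, $\tilde s=\tilde\beta=0$ at $(c,\lambda)=(0,0)$.
Fix $\mu\ne0$. For $\lambda'=0$, we have $\partial_c\tilde s=0$ and $\partial_c\tilde\beta\ne0$ at this point, so the Jacobian of
$(c,\lambda)\mapsto(\tilde s,\tilde\beta)$ is nonzero there. Now fix $\lambda'\neq0$ so small that the Jacobian remains nonzero.
By the lemma, $\partial_c\tilde s\ne0$.

By the inverse function theorem, there is a sequence $(c,\lambda)\to(0,0)$ along which $\tilde s=0$ and $\tilde\beta\,\partial_c\tilde s<0$.
Here $c\neq0$, because $\tilde s(0,\lambda)=0$ forces $\lambda=0$ and then $\tilde\beta=0$. Therefore,
\begin{equation}\label{eq-sign}
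s=0,\qquad \beta\,\partial_cs<0.
\end{equation}

We apply Lemma \ref{lemma-positive} along this sequence, with $x_0=0$, $\phi=\psi$, and $Y=\partial_cX$. The required limits follow from
\eqref{eq-psi0}, the convergence of $\psi$ to $(z,q|_{\lambda=0})$, and $Y(0)=\gamma_q'(c)$. By \eqref{eq-boundary-Y}, the Jacobi field
$J=-\beta\,Y\cdot\nu$ has boundary values $-\beta\,\partial_cs\;\xi_1(u)\cdot\nu$. They vanish near $0$. By \eqref{eq-sign},
they are nonnegative and not identically zero. Hence, $\psi$ has no zeros and $J>0$ in $U$.

Let $\Lambda$ be the first Dirichlet eigenvalue of $-\Delta-|\nabla\nu|^2$, with eigenfunction $\varphi>0$, and let $\mathbf n$ be the outer normal. Then,
\[
\Lambda\int_U\varphi J=-\oint J\,\dn\varphi\,d\sigma>0.
\]
Thus, $c$ is good for $\gamma_q$. Finally, we replace $q-q_*$ by an element of $\mathcal F$ as in \eqref{eq-flat}, and a good value persists.
The resulting function is arbitrarily close to $q_*$ in $C^M$.
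\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Let $\mathcal O$ be the open set of those $q$ in our neighborhood of $0$ in $\mathcal F$ for which $\gamma_q$ is a smooth Jordan curve of total curvature less than
$4\pi+\varepsilon$. We check that it is nonempty. The double point of $\gamma_0$ comes from $z_0$ and $-\bar z_0$, where $\arg z_0=\pi/6$.
For $q=iz^2$, the height $2\Re\int_0^z zq\,dz=-\frac12\Im z^4$ takes different values at these points.
By \eqref{eq-flat}, the same is true for some $q_1\in\mathcal F$.

As $\tau\to0$, the curves $\gamma_{\tau q_1}$ tend to $\gamma_0$ in $C^2$. So, a self-intersection could only come from a pair of points near
$z_0$ and $-\bar z_0$, where the heights differ. Hence, $\tau q_1\in\mathcal O$ for small $\tau>0$.

By Proposition \ref{prop-dense} and the Baire category theorem, there is a $q\in\mathcal O$ such that $\gamma_q$ has good values $c_k\to0$.
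Each gives a strictly stable minimal disk without branch points bounded by $\gamma_q$, and each of these disks has bounded curvature.
Their Weierstrass pairs tend to $(z,q)$ in $C^1$, and the corresponding values of $\beta$ are nonzero and tend to $0$.
By \eqref{eq-psi0}, the Gauss curvature at $z=0$ is $-(4+o(1))\beta^{-6}$, which tends to $-\infty$. Hence, infinitely many of the disks are distinct.
\end{proof}

\section{Continuous Families}\label{sec-family}

In this section, we prove Theorem \ref{thm-family}. We take $n=2$ and $r=8$, and set $d=r+5=13$.
We write $\|\cdot\|_\alpha$ for the $C^\alpha$-norm.

We first construct a family which solves the problem to a prescribed order in $c$. The branch point at $0$ is kept and the one at $\eta$ is opened up.

\begin{lemma}\label{lemma-high-order}
For any $N\ge2$, there is a smooth Jordan curve $\gamma_*$, arbitrarily close to $\gamma_0$ in $C^d$, such that $w(c,\gamma_*)$ satisfies $s=O(c^N)$.
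Moreover, at $c=0$, the pair $\psi/z$ has no zeros in $\overline U$, and the Jacobi field $J_*=\partial_cX\cdot\nu$ vanishes on $\partial U$ and nowhere in $U$.
\end{lemma}

\begin{proof}
For a real function $f(t)$, set $\ell_k^c(f)=\ell_k(f\circ u_c)$, with $\ell_k$ as in \eqref{eq-ell}.
Let $\mathcal T$ be the space of smooth functions supported in small punctured neighborhoods of $t_1$ and $t_2$.
We claim that the functionals $\partial_c^m\ell_k^c|_{c=0}$, for $m\ge0$ and $1\le k\le4$, are linearly independent on $\mathcal T$.

Near $x_j$, the equation $t=u_c(\sigma)$ defines $\sigma-x_j$ as an analytic function of $(t-t_j-c)^{1/3}$, with nonzero derivative and depending smoothly on $c$.
Thus, in the variable $t$, the kernels of $\partial_c^m\ell_1^c$ and $\partial_c^m\ell_2^c$ at $c=0$ blow up at $t_1$ with the exact orders $m+4/3$ and $m+5/3$,
and at $t_2$ with order at most $m+2/3$. The same holds for $\ell_3^c$ and $\ell_4^c$, with $t_1$ and $t_2$ interchanged.
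Derivatives of lower order blow up with order at most $m+2/3$. The claim follows by considering the largest $m$ in a linear relation.

Choose a smooth $f$ which vanishes near $t_1,t_2$ and separates the two strands at each double point of $\gamma_0$.
Adding an element of $\mathcal T$, we keep these properties and arrange
\[
\ell_k^c(f)=O(c^N)\ \text{ for }k=1,2,3,\qquad \ell_4^0(f)\ne0.
\]
Differentiate $w(c,\gamma_0+\tau fe_3)$ at $\tau=0$. The harmonic function $h=Y\cdot e_3$ has boundary values $(f+\dot s\xi\cdot e_3)(u_c)$,
and $h_x-ih_y=2p_c\dot q$. Hence,
\[
h_y(x_j)=0,\qquad h_{xy}(x_j)=-2p_c'(x_j)\dot b(x_j).
\]
Recall that $\dot b(0)=0$. By \eqref{eq-dual}, $\dot s$ is obtained from $(\ell_1^c(f),\ell_2^c(f),\ell_3^c(f))$ by an invertible matrix which is smooth in $c$.
So, $\dot s=O(c^N)$, and $\dot b(\eta)\ne0$ at $c=0$.

Consider the Taylor polynomial of degree $N-1$ in $c$ of $\tau^{-1}s(c,\gamma_0+\tau(f+\varphi)e_3)$. It is smooth in $(\tau,\varphi)$ and vanishes at $(0,0)$.
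By the claim, its derivative in $\varphi$ is invertible on a suitable $3N$-dimensional subspace of $\mathcal T$.
Hence, it vanishes for some $\varphi=O(\tau)$ in this subspace. For small $\tau>0$, the curve $\gamma_*=\gamma_0+\tau(f+\varphi)e_3$
is a Jordan curve with $s=O(c^N)$, and $b(\eta)\neq0$ at $c=0$.

Finally, apply Lemma \ref{lemma-positive} at $c=0$ as $\tau\to0$, with $x_0=\eta$, $\phi=\psi/z$, $\beta=b(\eta)/\eta$, and $Y=\partial_cX$.
We have $\phi\to(z-\eta,0)$ in $C^2$, $\phi(\eta)=(0,i\beta)$, and $Y(\eta)=e_1$. Also, $Y\cdot\nu=0$ on $\partial U$ since $\partial_cs=0$.
\end{proof}

Fix $N=141$ and such a curve $\gamma_*$, and set $w_*=w(0,\gamma_*)$. From now on, $\nu$ is computed from $\psi/z$, so it is regular at $0$.
The function $J_*$ is a first eigenfunction. Hence, it spans the Jacobi fields with zero boundary values, and $\dn J_*$ has no zeros by the Hopf lemma.

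We also need a singular Jacobi field. Let $\mathcal W$ be the scale invariant $C^{2,1/2}$-space of functions on $\overline U\setminus\{0\}$
which are $O(|z|^{-1/4})$ and vanish on $\partial U\setminus\{0\}$. Let $\chi_0$ be a radial cutoff, equal to $1$ near $0$ and supported in $|z|<1/2$.

\begin{lemma}\label{lemma-K}
For $w$ near $w_*$ with $\psi(0)=0$, there is a unique Jacobi field
\[
K=\chi_0\Im(z^{-2}+kz^{-1})+K^\flat,\qquad k\in\R,\quad K^\flat\in\mathcal W,\quad \int_UK^\flat J_*=0.
\]
The pair $(k,K^\flat)$ depends smoothly on $\psi$.
\end{lemma}

\begin{proof}
The barrier $|z|^{-1/4}\cos(\frac12\arg z-\frac\pi4)$ and Schauder estimates show that $\Delta$ maps $\mathcal W$ onto
the scale invariant $C^{0,1/2}$-space of functions which are $O(|z|^{-9/4})$. It is injective by reflection.
Multiplication by $|\nabla\nu|^2$ is compact between these spaces. So, the problem for $(k,K^\flat)$ has index zero.

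Consider a solution of the homogeneous problem at $w_*$. Green's formula with $J_*$, outside a shrinking half-disk, gives $\pi k\,\partial_yJ_*(0)=0$.
Hence, $k=0$. Then, $\Delta K^\flat\in L^4$ and the singularity of $K^\flat$ is removable. So, $K^\flat$ is a multiple of $J_*$ and must vanish.
The problem is therefore invertible at $w_*$, and hence nearby.
\end{proof}

We now adapt the system to $w_*$. At $w_*$, the functions $\dn J_*$ and $\dn K$ are linearly independent, since only the second is unbounded.
We replace $\xi$ by two smooth $\R^3$-valued functions $\xi_1,\xi_2$, vanishing near $t=0$, such that at $w_*$
\begin{equation}\label{eq-dual2}
\oint\xi_k(u)\cdot\nu\,\dn J_*\,d\sigma=\delta_{1k},\qquad \oint\xi_k(u)\cdot\nu\,\dn K\,d\sigma=\delta_{2k}.
\end{equation}
We take $s\in\R^2$ and drop the condition $a(\eta)=0$ from \eqref{eq-side}.

The linearization of the new system at $w_*$ has index zero, since $w_*$ is close to $w_0$. For an element of its kernel, we have $Y(0)=0$ and $\dot\psi(0)=0$.
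Thus, the Jacobi field $Y\cdot\nu$ is $O(|z|^3)$, with boundary values $\dot s\xi(u)\cdot\nu$. Green's formula with $J_*$ and $K$, together with \eqref{eq-dual2},
gives $\dot s=0$. Then, $Y\cdot\nu$ is a multiple of $J_*$ which is $O(|z|^3)$, so it vanishes. The last paragraph of the proof of
Lemma \ref{lemma-iso} now shows that the kernel is trivial.

Therefore, Proposition \ref{prop-solve} holds for the new system near $(w_*,\gamma_*)$. Henceforth, $w(c,\gamma)$ denotes its solution.
The family in Lemma \ref{lemma-high-order}, with $s$ replaced by $0$, is an approximate solution with error $O(c^N)$. By \eqref{eq-approx},
\begin{equation}\label{eq-start}
s(c,\gamma_*)=O(c^N),
\end{equation}
and the Jacobi field $J=\partial_cX\cdot\nu$ equals $J_*$ at $(0,\gamma_*)$.

We next linearize $s$ with respect to the curve. For a variation $f:\R/L\mathbb Z\to\R^3$, define $Pf=(P_1f,P_2f)$ by
\[
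P_1f(c)=\oint f(u)\cdot\nu\,\dn J\,d\sigma,\qquad P_2f(c)=\oint\big(f(u)-f(c)\big)\cdot\nu\,\dn K\,d\sigma,
\]
where $u,\nu,J,K$ belong to $w(c,\gamma)$. The second integral converges since $u-c=O(\sigma^3)$.
By \eqref{eq-dual2}, the matrix $M=(P_j\xi_k)$ is close to the identity.

Let $Y$ be the variation of $X$ at fixed $c$, so that \eqref{eq-boundary-Y} holds. The Jacobi field $(Y-f(c))\cdot\nu$ is $O(|z|^3)$, and we pair it with $K$
in Green's formula. We also pair $Y\cdot\nu$ with $J$, whose boundary values are $\partial_cs\,\xi(u)\cdot\nu$. The result is
\begin{equation}\label{eq-Ds}
M\,D_\gamma s[f]=-Pf+O\big(|\partial_cs|\,\|f\|_d\big).
\end{equation}

To invert $P$, we need to keep track of high derivatives. Fix a small $\delta>0$. For $\theta\ge1$, we call $\gamma$ {\it $\theta$-admissible} if
$\gamma-\gamma_*$ is a trigonometric polynomial of degree at most $\theta$ and $\|\gamma-\gamma_*\|_d\le\delta$.
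By Bernstein's inequality, $\|\gamma\|_{d+j}\le C_j\theta^j$. Constants below are independent of $\theta$ and of such $\gamma$.

A function of $c\in[-\delta,\delta]$, with values in a Banach space, is {\it moderate} if it is bounded and its $j$-th derivative is at most $C_j\theta^{j-1}$ for each $j\ge1$.
We claim that $w$, $\partial_cw$, and $\partial_c^2w$ are moderate. For $j\ge2$, differentiation of $\mathcal N=0$ expresses $D_w\mathcal N\,\partial_c^jw$ as a sum of terms
\[
D_w^k\mathcal N[\partial_c^{j_1}w,\dots,\partial_c^{j_k}w],\qquad k\ge2,\quad j_1+\dots+j_k=j.
\]
Since $D_w^k\mathcal N$ involves at most $r+2+k$ derivatives of $\gamma$, its norm is $O(\theta^{(k-3)_+})$.
An induction gives $\partial_c^jw=O(\theta^{(j-3)_+})$, which is the claim. By differentiating the linear problem in Lemma \ref{lemma-K},
we see that $(k,K^\flat)$ is moderate as well.

A linear operator $\mathcal R$, from functions on $\R$ to functions of $c$, is {\it negligible} if, for each integer $m\ge0$,
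\begin{equation}\label{eq-negligible}
\|\mathcal Rf\|_m\le C_m\big(\|f\|_{m+1/4}+\theta^m\|f\|_{1/4}\big).
\end{equation}
By interpolation, the right-hand side controls $\theta^j\|f\|_{m-j+1/4}$ for $0\le j\le m$. Set
\[
\mathcal Af(c)=\int_\R\frac{f(c+\zeta^3)-f(c)}{\zeta^3}\,d\zeta,\qquad
\mathcal Bf(c)=\int_\R\frac{f(c+\zeta^3)-f(c)}{\zeta^2}\,d\zeta.
\]
Up to nonzero real factors, these are the Fourier multipliers $i\operatorname{sgn}(\tau)|\tau|^{2/3}$ and $|\tau|^{1/3}$.

\begin{lemma}\label{lemma-structure}
Let $\gamma$ be $\theta$-admissible, and set $Q_1f=(P_1f)'$ and $Q_2f=P_2f$. Then, for $j=1,2$,
\[
Q_jf=\kappa_j\Big[\nu_0\cdot\mathcal Af+\Big(\frac j2\,\nu_1+\lambda_j\nu_0\Big)\cdot\mathcal Bf\Big]+\mathcal R_jf.
\]
Here, $\mathcal R_j$ is negligible, and the scalars $\kappa_j,\lambda_j$ and vectors $\nu_0,\nu_1$ are moderate. Moreover,
$|\nu_0|=1$, $\nu_0\cdot\nu_1=0$, and $|\kappa_j|$ and $|\nu_1|$ are bounded away from zero.
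\end{lemma}

\begin{proof}
Near $\sigma=0$, the quotient $(u-c)/\sigma^3$ is positive and moderate in $C^6$. Hence, there is a polynomial $\zeta(\sigma)$ of degree at most $6$,
with moderate coefficients, such that $\zeta(0)=0$, $\zeta'(0)>0$, and $(u-c-\zeta^3)/\sigma^9$ is moderate in $L^\infty$.
We use $\zeta$ as a coordinate near $0$ and write
\[
\nu=\nu_0+\nu_1\zeta+O(\zeta^2).
\]
Since $\partial_cX=\gamma'(c)+O(|z|^3)$, we have $\gamma'(c)\cdot\nu_y(0)=J_y(0)\ne0$. The Gauss map is conformal, so $\nu_x(0)\neq0$ and $\nu_1\ne0$.

We differentiate $P_1f$ in $c$ and integrate by parts:
\[
Q_1f=-\oint\big(f(u)-f(c)\big)\cdot\partial_\sigma\Big(\frac{\partial_cu\;\dn J}{u'}\,\nu\Big)d\sigma
+\oint f(u)\cdot\partial_c(\nu\,\dn J)\,d\sigma.
\]
There is no contribution from $\sigma=0$, and the last term is negligible. Since $\partial_cu(0)=1$, the scalar $\partial_cu\,\dn J/u'$ is a nonzero multiple of
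$\zeta^{-2}+\lambda\zeta^{-1}+\cdots$ for some $\lambda$. Note that
\[
\partial_\zeta\big[(\zeta^{-2}+\lambda\zeta^{-1}+\cdots)\,\nu\big]
=-2\Big[\nu_0\zeta^{-3}+\frac12(\nu_1+\lambda\nu_0)\zeta^{-2}\Big]+O(1).
\]
On the other hand, by Lemma \ref{lemma-K}, $\nu\,\dn K\,d\sigma$ is a nonzero multiple of
\[
\big[\nu_0\zeta^{-3}+(\nu_1+\lambda_2\nu_0)\zeta^{-2}+O(|\zeta|^{-5/4})\big]d\zeta.
\]
The coefficients and the remainders, in the indicated weighted norms, are moderate.

It remains to identify the negligible terms. Suppose $u_1(c),u_2(c)$ are moderate and $|\partial_c^j(u_1-u_2)|\le C_j\theta^j\epsilon$ for all $j$, with $\epsilon\le1$.
By the chain rule, $|\partial_c^m(f(u_1)-f(u_2))|$ is at most $\epsilon^{1/4}$ times the right-hand side of \eqref{eq-negligible}.

With $u_1=u$, $u_2=c$, and $\epsilon=|\sigma|^3$, this shows that the remainders in the kernels are negligible, since $|\sigma|^{3/4-5/4}$ is integrable.
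With $u_2=c+\zeta^3$ and $\epsilon=|\sigma|^9$, it allows us to replace $f(u)$ by $f(c+\zeta^3)$ in the two singular terms, since $|\sigma|^{9/4-3}$ is integrable.
Finally, the contributions away from $\sigma=0$, and those to $\mathcal A$ and $\mathcal B$ away from $\zeta=0$, have integrable kernels and are negligible.
\end{proof}

The factor $j/2$ distinguishes the two equations. It is what makes the system elliptic.

\begin{prop}\label{prop-inverse}
There is a $\rho>0$ with the following property. For any $\theta$-admissible $\gamma$ and any $g\in C^\infty([-\delta,\delta];\R^2)$, there is a smooth periodic $f$ such that
$Pf=g$ on $[-\rho,\rho]$ and, for each $m\ge0$,
\[
\|f\|_m\le C_m\big(\|g\|_{m+1}+\theta^m\|g\|_1\big).
\]
\end{prop}

\begin{proof}
{\it Step 1.} We invert $Q=(Q_1,Q_2)$. Up to constant factors, $\mathcal A^{-1}$, $\mathcal B^{-1}$, and $\mathcal B\mathcal A^{-1}$ are the convolutions with
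$\operatorname{sgn}(t)|t|^{-1/3}$, $|t|^{-2/3}$, and $\operatorname{sgn}(t)|t|^{-2/3}$. Let $\mathcal I$ be any of these three operators,
and let $h$ be supported in $[-2\rho,2\rho]$. Then, $|\mathcal Ih|\le C\rho^{1/3}\|h\|_0$ and $\|\mathcal Ih\|_{1/3}\le C\|h\|_0$. Hence,
\begin{equation}\label{eq-Riesz}
\|\mathcal Ih\|_{1/4}\le C\rho^{1/12}\|h\|_0,\qquad \|\mathcal Ih\|_{m+1/3}\le C_m\|h\|_m.
\end{equation}
Let $\chi_1$ be a cutoff supported in $(-\delta,\delta)$ and equal to $1$ on $[-\delta/2,\delta/2]$. For $h=(h_1,h_2)$, let $f$ be the periodic extension of
\[
\chi_1\big(\nu_0\,\mathcal A^{-1}h_1+\nu_1\,\mathcal B^{-1}h_2\big).
\]
The commutators of $\mathcal A$ and $\mathcal B$ with $\chi_1\nu_0$ and $\chi_1\nu_1$ are negligible, because their kernels gain a factor $\min\{|\zeta|^3,1\}$.
The periodic extension also adds only negligible terms. By Lemma \ref{lemma-structure}, we obtain on $[-\delta/2,\delta/2]$
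\[
Qf=\mathsf Eh+\mathcal Kh,\qquad
\mathsf E=\begin{pmatrix}\kappa_1&\frac12\kappa_1|\nu_1|^2\\ \kappa_2&\kappa_2|\nu_1|^2\end{pmatrix},
\]
where $\mathcal Kh$ is a sum of negligible operators applied to the functions $\mathcal Ih_j$. The matrix $\mathsf E$ has a moderate inverse.

Let $\chi$ be a cutoff supported in $[-2\rho,2\rho]$ and equal to $1$ on $[-\rho,\rho]$. By \eqref{eq-negligible} and \eqref{eq-Riesz},
$\|\mathcal Kh\|_0\le C\rho^{1/12}\|h\|_0$. For small $\rho$, the equation
\[
h+\chi\mathsf E^{-1}\mathcal Kh=\chi\mathsf E^{-1}g
\]
therefore has a continuous solution with $\|h\|_0\le C\|g\|_0$. By the same estimates and interpolation, $\mathcal K$ gains any order of H\"older regularity less than $1/12$.
So, $h$ is smooth. Moreover, $\|\mathcal Ih\|_{m+1/4}\le\epsilon\|h\|_m+C_{m,\epsilon}\|h\|_0$ for any $\epsilon>0$. Absorbing this term, we get
$\|h\|_m\le C_m(\|g\|_m+\theta^m\|g\|_0)$.

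Denote the resulting $f$ by $\mathcal Gg$. Then, $Q\mathcal Gg=g$ on $[-\rho,\rho]$, and
\[
\|\mathcal Gg\|_m\le C_m\big(\|g\|_m+\theta^m\|g\|_0\big),\qquad \|\mathcal Gg\|_0\le C\rho^{1/3}\|g\|_0,
\]
where the last constant is independent of $\rho$.

{\it Step 2.} We adjust a constant of integration. Set $f^\sharp=\xi_1-\mathcal GQ\xi_1$, so that $\|f^\sharp\|_m\le C_m\theta^m$.
On $[-\rho,\rho]$, we have $P_2f^\sharp=0$, and $P_1f^\sharp$ is a constant $M_{11}(0)+O(\rho^{1/3})$. This is at least $1/2$ for small $\rho$.
The desired function is $\mathcal G(g_1',g_2)+\alpha f^\sharp$, with $\alpha=O(\|g\|_1)$ chosen so that the first equation holds at $c=0$.
\end{proof}

We are now ready to correct the approximate family to an actual one.

\begin{proof}[Proof of Theorem \ref{thm-family}]
Take $\theta_0$ large, and set
\[
\theta_{k+1}=\theta_k^{3/2},\qquad \rho_0=3/\theta_0\le\rho,\qquad \rho_{k+1}=\rho_k-1/\theta_k,\qquad I_k=[-\rho_k,\rho_k].
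\]
Then, $\rho_k\ge1/\theta_0$ for all $k$. Let $\chi^{(k)}$ be a cutoff supported in $I_k$ and equal to $1$ on $I_{k+1}$, with $\|\chi^{(k)}\|_m\le C_m\theta_k^m$.
Let $\Pi_k$ be a de la Vall\'ee Poussin operator with values in the trigonometric polynomials of degree at most $\theta_k$.
It is uniformly bounded on each $C^m$, and $\|f-\Pi_kf\|_d\le C_m\theta_k^{-m}\|f\|_{d+m}$.

Starting from $\gamma^{(0)}=\gamma_*$, we construct $\theta_k$-admissible curves $\gamma^{(k)}$ such that $s^{(k)}=s(\cdot,\gamma^{(k)})$ satisfies
\begin{equation}\label{eq-induction}
E_k\equiv\sup_{I_k}|s^{(k)}|\le\theta_k^{-140}.
\end{equation}
For $k=0$, this follows from \eqref{eq-start} with $N=141$.

Given $\gamma^{(k)}$, set $g=\chi^{(k)}Ms^{(k)}$. Then, $\|g\|_0\le CE_k$ and $\|g\|_m\le C_m\theta_k^m$. Interpolating between $C^0$ and $C^{10m}$, we get
$\|g\|_m\le C_m\theta_k^mE_k^{9/10}$. Similarly, $|\partial_cs^{(k)}|\le C\theta_kE_k^{9/10}$ on $I_{k+1}$. By Proposition \ref{prop-inverse}, there is an $f_k$ with $Pf_k=g$ on $I_k$ and
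\begin{equation}\label{eq-fk}
\|f_k\|_m\le C_m\theta_k^{m+1}E_k^{9/10}.
\end{equation}
Set $\gamma^{(k+1)}=\gamma^{(k)}+\Pi_{k+1}f_k$. By \eqref{eq-induction} and \eqref{eq-fk}, the sum of the $C^d$-norms of the corrections is small.
Hence, $\gamma^{(k+1)}$ is $\theta_{k+1}$-admissible.

For small $\delta$, the second derivative of $s$ with respect to $\gamma\in C^d$ is bounded. Taylor's formula and \eqref{eq-Ds} give
\begin{equation}\label{eq-recursion}
\begin{split}
E_{k+1}&\le C\Big(\|f_k\|_d^2+\sup_{I_{k+1}}|\partial_cs^{(k)}|\,\|f_k\|_d+\|f_k-\Pi_{k+1}f_k\|_d\Big)\\
&\le C\theta_k^{28}E_k^{9/5}+C_m\theta_k^{14-m/2},
\end{split}
\end{equation}
for any $m$. Suppose $E_k\le\theta_k^{-\alpha}$ for some $\alpha\ge140$. Taking $m$ large in \eqref{eq-recursion}, we obtain
\[
E_{k+1}\le C_\alpha\theta_k^{-8\alpha/5}\le\theta_{k+1}^{-21\alpha/20},
\]
provided $\theta_k$ is large in terms of $\alpha$. With $\alpha=140$ and $\theta_0$ large, this completes the induction.
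Used repeatedly, it also shows that $E_k=O(\theta_k^{-\alpha})$ for every $\alpha$.

By \eqref{eq-fk}, the curves $\gamma^{(k)}$ converge in $C^\infty$ to a curve $\gamma$, and $s(c,\gamma)=0$ for $|c|\le1/\theta_0$.
For large $\theta_0$, this curve is $C^d$-close to $\gamma_*$, which we may take close to $\gamma_0$.
Hence, it is a smooth Jordan curve of total curvature less than $6\pi+\varepsilon$.

By \eqref{eq-boundary}, the solutions $w(c,\gamma)$ give minimal disks $X_c$ bounded by $\gamma$. Since $\psi/z$ has no zeros, the only branch point of $X_c$ is $z=0$.
It is mapped to $\gamma(c)$, so the disks are distinct. Finally, the normal velocity $J$ vanishes on $\partial U$ and is $C^1$-close to $J_*$.
Since $J_*$ has no zeros in $U$ and $\dn J_*$ has none on $\partial U$, we conclude that $J$ has no zeros in $U$.
\end{proof}

\end{document}
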